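\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\A{\mathbb A}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cH{\mathcal H}
\newcommand\cS{\mathcal S}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\gr{\operatorname{gr}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\bra{\langle}
\newcommand\ket{\rangle}
\newcommand\PP{({\bf P}_1,{\bf P}_2)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{exa}{Example}
\newtheorem*{rmk}{Remark}

\begin{document}

\title{Cohomology of quiver moduli from rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the moduli space of rational curves counted by the tropical vertex degenerates flatly to the spectrum of the cohomology ring of a moduli space of quiver representations. The $q$-deformed Gromov--Witten invariant which Filippini and Stoppa identified with a Poincar\'e polynomial is therefore the Hilbert function of the scheme of curves. Such a degeneration exists for every acyclic quiver, every generic stability condition and in every characteristic. For nonprimitive classes it computes intersection Betti numbers.
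\end{abstract}

\maketitle

\section{Introduction}

In \cite{FS} Filippini and Stoppa used the refined multiplicities of Block and G\"ottsche \cite{BG} to define a $q$-deformation $\widehat N[\PP]$ of the Gromov--Witten invariants $N[\PP]$ of \cite{GPS}. The latter count rational curves on a weighted projective plane, with points of prescribed multiplicities on two toric divisors. The main result of \cite{FS}, Theorem 5.3, concerns primitive $(|{\bf P}_1|,|{\bf P}_2|)$. It states that $\widehat N[\PP]$ is the symmetrized Poincar\'e polynomial of a moduli space $\cM\PP$ of representations of a complete bipartite quiver. The case $q=1$ is due to Reineke and Weist \cite{RW}.

This identity has since been extended a long way. Bousseau interpreted $\widehat N$ through higher genus invariants, and matched it with refined Donaldson--Thomas invariants for all classes and all acyclic configurations of directions (\cite{Bo} section 8). By \cite{MR} these are intersection Poincar\'e polynomials. More general quivers are treated in \cite{CM,AB,AB2}, positivity in \cite{DMa}, and a categorification on the quiver side in \cite{KhS}. As far as we know, all the established correspondences between these curves and quivers are equalities of numbers or of generating series.

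Our first aim is to lift the identity to an isomorphism of rings. In the primitive case the moduli space $\mathcal C$ of stable maps which defines $N[\PP]$ turns out to be a finite scheme. Its points are curves parametrized by polynomials, and degree in the roots of these polynomials filters its ring of functions. Theorem \ref{comparison} gives, for all positions of the prescribed points,
\begin{equation}\label{main}
\gr\cO(\mathcal C)\cong H^*(\cM\PP,\C),\qquad
\widehat N[\PP]=\sum_j \dim\gr_j\cO(\mathcal C)\,q^{j-\frac12\dim\cM\PP}.
\end{equation}
So the genus zero curves determine the cohomology ring of the quiver moduli space, together with its tautological classes. The theorems of Reineke--Weist and Filippini--Stoppa are the resulting equalities of lengths and of Hilbert series. The isomorphism holds over any field. For nonprimitive classes, the same theorem shows that the refined BPS invariant is again a Hilbert function, namely that of the parametrized curves with a nonspecial point of contact at infinity.

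Our second aim is to reach the other stability conditions, and with them the chambers of a perturbed scattering diagram. Suppose that the prescribed points are defined over a valued field. Their valuations form a stability parameter $\theta$. Theorem \ref{limit} shows that for generic $\theta$ the flat limit of the scheme of curves is $\Spec H^*(\cM^\theta)$. This holds for every acyclic quiver, and \eqref{main} is the special case given by rescaling the parameter on the curves.

Section \ref{curves} writes down equations for the curves. Section \ref{hall} shows that the resulting ideal is spanned by twisted commutators in the cohomological Hall algebra. Section \ref{flat} computes flat limits from this description, and section \ref{hilbert} returns to $\widehat N$. We end with examples showing that neither acyclicity nor the condition on the contact point can be dropped.

Several ingredients have precedents. The passage from a rational curve to the roots of its parametrization, and the reciprocity constraint, are standard (see e.g.\ \cite{Mi}). The tautological relations on the quiver side are those of \cite{FR}. Our equations have the shape of the Bethe equations of gauge theory \cite{NS}, which occur in the Vafa--Intriligator formula of \cite{On}. When all entries of the dimension vector equal $1$ the moduli spaces are toric, and Theorem \ref{limit}(i) is then a form of known results on Batyrev rings \cite{Ba,FOOO,GW}. For a single curve singularity, schemes of parametrizations were related to compactified Jacobians in \cite{FGS,OY}.

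\section{Rational curves}\label{curves}

Let $Q$ be an acyclic quiver with vertex set $Q_0$ and $n_{ij}$ arrows from $i$ to $j$. We write
\[
\chi(e,e')=\sum_i e_ie'_i-\sum_{i,j}n_{ij}e_ie'_j,\qquad \bra e,e'\ket=\chi(e',e)-\chi(e,e'),\qquad |e|=\sum_i e_i .
\]
Fix a dimension vector $d\neq0$. The notation $0<e<d$ means that $e$ and $d-e$ are nonzero dimension vectors.

Let $\A_d$ be the affine space of tuples $(F_i)_{i\in Q_0}$ of monic polynomials in $z$ with $\deg F_i=d_i$. We denote their roots by $\sigma_\alpha$, where each of the $|d|$ indices $\alpha$ lies over a vertex $i(\alpha)$, and put $n_{\alpha\beta}=n_{i(\alpha)i(\beta)}$. The coordinate ring $\cH_d$ of $\A_d$ consists of the polynomials in the $\sigma_\alpha$ which are symmetric in the roots of each $F_i$. It is graded by $\deg\sigma_\alpha=1$. All this is defined over $\Z$, and we extend scalars as needed.

\begin{defn}
For a tuple of units $c=(c_i)_{i\in Q_0}$ of the base ring, $Z_c\subset\A_d$ is the closed subscheme defined by
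\begin{equation}\label{eqs}
E_i:=\prod_jF_j^{n_{ij}}-c_i\prod_jF_j^{n_{ji}}\equiv0\pmod{F_i},\qquad i\in Q_0 .
\end{equation}
\end{defn}

Translation of $z$ preserves $Z_c$. Choose scalars $\rho_i$ with $\sum\rho_id_i=1$. We take them in $\Z$ when $d$ is indivisible, and otherwise we work over $\Q$. The hyperplane $\overline\A_d=\{\sum_\alpha\rho_{i(\alpha)}\sigma_\alpha=0\}$ is a slice for the translations. Thus $Z_c\cong\mathbb G_a\times\overline Z_c$, where $\overline Z_c=Z_c\cap\overline\A_d$.

A set $T$ of indices has \emph{type} $e$ if it contains $e_i$ indices over $i$. We write $T^c$ for its complement, and set
\[
\Pi(T)=\prod_{\alpha\in T,\ \beta\notin T}(\sigma_\beta-\sigma_\alpha)^{n_{\alpha\beta}},\qquad
\gamma_i=(-1)^{\sum_jn_{ij}d_j}c_i,\qquad
\omega(e)=(-1)^{\sum n_{ij}e_ie_j}c^e ,
\]
where $c^e=\prod c_i^{e_i}$.

\begin{lem}\label{cuts}
In the ring $\cO(Z_c)\otimes_{\cH_d}\Z[\sigma]$ we have $\Pi(T)=\gamma^e\,\Pi(T^c)$ for all $T$ of type $e$. In particular $\omega(d)=1$ on $Z_c$.
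\end{lem}
\begin{proof}
For $T=\{\alpha\}$ this is the equation $E_{i(\alpha)}(\sigma_\alpha)=0$. Next, $\sigma_\beta-\sigma_\alpha$ is a unit whenever $n_{\alpha\beta}>0$. Indeed, suppose that some such difference vanishes modulo a prime ideal. Order the vertices so that arrows increase, and choose the difference with $i(\alpha)$ minimal. Then $\Pi(\{\alpha\})$ vanishes and $\Pi(\{\alpha\}^c)$ does not, which is impossible.

Now multiply the equations for all $\alpha\in T$. The differences with both indices in $T$ occur equally on the two sides, and may be cancelled. When $T$ contains all indices we get $\gamma^d=1$, and $\gamma^d=\omega(d)$.
\end{proof}

We now describe the geometry of \cite{GPS} section 0.4. Fix ordered partitions ${\bf P}_1=(p_{1i})$, ${\bf P}_2=(p_{2j})$ of lengths $\ell_1,\ell_2$ and sizes $ka,kb$, where $a,b$ are coprime positive integers. Consider the toric surface with rays $(-1,0)$, $(0,-1)$, $(a,b)$ and divisors $D_1,D_2,D_{\rm out}$. Identify the complement of $D_{\rm out}$ with $\A^2$, so that $D_1=\{y=0\}$ and $D_2=\{x=0\}$. Then $\xi=x^a/y^b$ is a coordinate on the open orbit of $D_{\rm out}$.

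Blow up distinct points $(u_i,0)$ and $(0,v_j)$, with $u_i,v_j\in\C^*$, and delete the torus fixed points. Let $\mathcal C$ be the moduli space of genus zero stable maps to this surface, relative to $D_{\rm out}$, with one contact point of order $k$. Their class has degrees $p_{1i},p_{2j}$ on the exceptional divisors and degree zero on the strict transforms of $D_1,D_2$. The invariant $N[\PP]$ is the degree of the virtual class of $\mathcal C$. Rescaling $x$ moves any chosen contact point to $\xi=1$, and we write $\mathcal C_1$ for the locus of maps with this contact point.

Let $\mathcal K$ be the quiver with $\ell_1$ sources $i$, $\ell_2$ sinks $j$, and one arrow from each source to each sink. Take $d=\PP$, $c_i=u_i$ and $c_j=v_j^{-1}$, and write $G_j$ for the polynomials at the sinks. Then \eqref{eqs} becomes
\begin{equation}\label{plane}
y=\prod_iF_i,\quad x=\prod_jG_j,\qquad x\equiv u_i\pmod{F_i},\quad y\equiv v_j\pmod{G_j}.
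\end{equation}

For any $Q$, we call $c$ \emph{nonspecial} if $\omega(d)=1$, while $\omega(e)\ne1$ for all $0<e<d$ with $\bra e,d\ket=0$. For $\mathcal K$ and $k=1$ there are no such $e$. For $\mathcal K$ and any $k$, the form $\bra-,-\ket$ vanishes on the lattice $\{e:\bra e,d\ket=0\}$. So $\omega$ is a character of this lattice, and every character arises from some $c$. Hence the nonspecial $c$ contain a dense open subset of a component of $\{\omega(d)=1\}$.

\begin{prop}\label{maps}
If $c$ is nonspecial then $\mathcal C_1$ is open and closed in $\mathcal C$, and it is the quotient of $\overline Z_c$ by a free action of $\mu_k$. If $k=1$ then $\mathcal C=\mathcal C_1\cong\overline Z_c$.
\end{prop}
\begin{proof}
Removing $D_{\rm out}$ and the strict transforms of $D_1,D_2$ leaves the affine surface
\[
U=\Big\{yy'=\prod_i(x-u_i),\ \ xx'=\prod_j(y-v_j)\Big\}.
\]
Consider a family of maps with smooth domain and unexpanded target, which meet the complement of $U$ only at one point of $D_{\rm out}$, with order $k'$. Locally on the base, choose a coordinate $z$ with the contact point at infinity. The family is then a pair of polynomials $y,x$ of degrees $k'a,k'b$, with invertible leading coefficients $y_0,x_0$, such that $y$ divides $\prod(x-u_i)$ and $x$ divides $\prod(y-v_j)$.

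As the $u_i$ are distinct, the divisor $\{y=0\}$ is the disjoint union of the subschemes where $x=u_i$. Therefore $y=y_0\prod F_i$ for unique monic $F_i$ dividing $x-u_i$, and likewise $x=x_0\prod G_j$. Conversely such factorizations imply the two divisibility conditions. The degrees of the $F_i,G_j$ are the degrees on the exceptional divisors, and they form a vector $e$ with $\bra e,d\ket=0$. Lemma \ref{cuts}, applied to $u_i/x_0$ and $v_j/y_0$, shows that the contact point $\xi=x_0^a/y_0^b$ satisfies
\begin{equation}\label{contact}
\xi^{k'}=\omega(e).
\end{equation}
In particular it is locally constant. Where $\xi=1$ we can make $x$ and $y$ monic by rescaling $z$, \'etale locally and uniquely up to $\mu_k$. So for $e=d$ these maps form an open substack $[\overline Z_c/\mu_k]$ of $\mathcal C$.

It remains to see that every point of $\mathcal C_1$ is of this kind. The strict transforms of $D_1,D_2$ are not complete and the class has degree zero on them, so the image avoids them. The open orbit of $D_{\rm out}$ is affine, so components in the expansion of the target map to fibres. Every connected piece of the domain over the expansion thus contains the relative marked point. Hence there is at most one such piece, and it lies over $\xi=1$.

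Since the genus is zero and $U$ is affine, each noncontracted component outside the expansion meets $D_{\rm out}$ exactly once, at $\xi=1$. Its degree vector satisfies $\omega(e)=1$ by \eqref{contact}, and these vectors add up to $d$. As $c$ is nonspecial there is only one such component. Stability then excludes expansions and contracted components. The same reasoning, applied to the normalization of the image, shows that the map is birational, so $\mu_k$ acts freely. Finally, if $k=1$ then every stable map has a single component meeting $U$ which is not contracted, and \eqref{contact} forces $\xi=1$.
\end{proof}

\section{Hall algebra}\label{hall}

The ring $\cH_d$ is also the cohomology of the stack of all complex representations of $Q$ of dimension $d$. The roots of $F_i$ are the Chern roots of the tautological bundle $\mathcal U_i$, and degree $j$ corresponds to $H^{2j}$.

Pushing forward from the stack of short exact sequences defines an associative product on $\cH=\bigoplus_e\cH_e$ (\cite{KS} section 2). For $f\in\cH_e$, attached to the subrepresentation, and $g\in\cH_{d-e}$, it is given by
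\begin{equation}\label{shuffle}
f*g=\sum_{T\text{ of type }e}f(\sigma_T)\,g(\sigma_{T^c})\,\frac{\Pi(T)}{\Delta(T)},\qquad
\Delta(T)=\prod_{\substack{\alpha\in T,\ \beta\notin T\\ i(\alpha)=i(\beta)}}(\sigma_\beta-\sigma_\alpha).
\end{equation}
Its degree is $\deg f+\deg g-\chi(e,d-e)$.

Fix $\theta\in\Z^{Q_0}$, with slope function $\mu(e)=\theta(e)/|e|$. A representation is semistable if no subrepresentation has larger slope. Let $\mathfrak M_e$ be the stack of semistable complex representations, and $\cM^\theta_e$ its projective moduli space. Take coefficients in a field $\Bbbk$ and put $\cS_e=H^*(\mathfrak M_e,\Bbbk)$. The next statement is well known over $\Q$ (see \cite{FR}). We recall the argument of Atiyah and Bott \cite{AtB}, because we need it in every characteristic.

\begin{lem}\label{pbw}
The restriction $\cH_e\to\cS_e$ is onto. For each $e\neq0$ lift a homogeneous basis of $\cS_e$ to $\cH_e$, and call the lifts generators. Then the ordered monomials $\phi_1*\cdots*\phi_s$, formed from generators of strictly decreasing slopes and total dimension $e$, are a basis of $\cH_e$. Those with $s\ge2$ span the kernel of the restriction.
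\end{lem}
\begin{proof}
The Harder--Narasimhan stratum of type $(e^1,\dots,e^s)$ is a vector bundle stack over $\mathfrak Y=\prod\mathfrak M_{e^r}$. Along $\mathfrak Y$ its normal bundle is $\bigoplus_{r<r'}\operatorname{Ext}^1(M_r,M_{r'})$, where the $M_r$ are the semistable factors.

Each summand has weight one for the scalar automorphisms of $M_{r'}$. These automorphisms define a map $B\C^*\times\mathfrak Y\to\mathfrak Y$, and so an injective ring homomorphism $H^*(\mathfrak Y)\to H^*(\mathfrak Y)[t]$. It sends the Euler class of the summand to a monic polynomial. Hence the Euler class of the normal bundle is not a zero divisor.

The Thom--Gysin sequences therefore break into short exact sequences, and $\cH_e$ is filtered with quotients $\bigotimes_r\cS_{e^r}$. The stack of flags of type $(e^1,\dots,e^s)$ maps onto the closure of the stratum, isomorphically over the stratum. So $\phi_1*\cdots*\phi_s$ represents $\phi_1\otimes\cdots\otimes\phi_s$ in the corresponding quotient.
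\end{proof}

The semistable representations of slope zero form an abelian category closed under extensions. Thus $\cS=\bigoplus_{\theta(e)=0}\cS_e$ is an algebra, and restriction to it is multiplicative. For nonprimitive classes we use the following theorem of Davison and Meinhardt (\cite{DM} Theorems A and C with zero potential; see also \cite{MR}).

\begin{thm}\label{DM}
Suppose that $\operatorname{char}\Bbbk=0$ and that $\bra-,-\ket$ vanishes on $\ker\theta$. Then $\cS$ has an exhaustive, increasing, multiplicative filtration by graded subspaces, indexed by nonnegative integers, with the following property. The associated graded algebra is freely generated by a graded space $V=\bigoplus_{e\ne0}V_e$, subject only to
\[
f*g=(-1)^{\chi(e,e')}g*f\qquad\text{for $f,g$ of dimensions $e,e'$}.
\]
Here $V_e\cong IH^{2*}(\cM^\theta_e)\otimes\Bbbk[t]$, with $\deg t=1$, if there is a stable representation of dimension $e$, and $V_e=0$ otherwise.
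\end{thm}

We now return to $Z_c$, over a field $K$, and assume $\omega(d)=1$. Put $\lambda_i=(-1)^{d_i-1}\gamma_i$. Since $e_i(d_i-1)\equiv e_i(d_i-e_i)$ modulo $2$, we have
\begin{equation}\label{lambda}
\lambda^e=(-1)^{\sum e_i(d_i-e_i)}\gamma^e=(-1)^{\chi(e,d-e)}\omega(e),\qquad\lambda^d=1 .
\end{equation}
For $0<e<d$, $f\in\cH_e$ and $g\in\cH_{d-e}$, define the twisted commutator
\[
[f,g]=f*g-\lambda^e\,g*f\in\cH_d .
\]
Expanding both sides gives two identities, in which $f$ has dimension $e$ and the total dimension is $d$:
\begin{equation}\label{identities}
[f,g]=-\lambda^e[g,f],\qquad [f*g,h]=[f,g*h]+\lambda^e[g,h*f].
\end{equation}

\begin{prop}\label{ideal}
The ideal of $Z_c$ in $\cH_d$ is the $K$-linear span of the twisted commutators.
\end{prop}
\begin{proof}
By \eqref{shuffle} and \eqref{lambda},
\begin{equation}\label{bracket}
[f,g]=\sum_{T\text{ of type }e}f(\sigma_T)\,g(\sigma_{T^c})\,\frac{\Pi(T)-\gamma^e\Pi(T^c)}{\Delta(T)}.
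\end{equation}
Any element of $\cH_d$ is a sum of products $r'(\sigma_T)r''(\sigma_{T^c})$ with $r'\in\cH_e$ and $r''\in\cH_{d-e}$. So the span of the commutators is an ideal.

Let $J$ be the ideal of $Z_c$, fix $T$, and view $\cH_e\otimes\cH_{d-e}$ as a subring of $K[\sigma]$. By Lemma \ref{cuts}, $\Pi(T)-\gamma^e\Pi(T^c)$ lies in $J\cdot K[\sigma]$. As $K[\sigma]$ is free over $\cH_e\otimes\cH_{d-e}$, it lies in $J\cdot(\cH_e\otimes\cH_{d-e})$. Dividing by $\Delta(T)$ and summing over $T$ is an $\cH_d$-linear map $\cH_e\otimes\cH_{d-e}\to\cH_d$. Hence $[f,g]\in J$.

Conversely, if $|d|=1$ then $J=0$. Otherwise let $e$ be the $i$th basis vector and take $f=\sigma^r$, $g=1$. Then \eqref{bracket} is
\[
\pm\sum_{i(\alpha)=i}\frac{\sigma_\alpha^r\,E_i(\sigma_\alpha)}{F_i'(\sigma_\alpha)} .
\]
Up to sign this is the coefficient of $z^{-r-1}$ in the expansion of $E_i/F_i$ at infinity. Over any ring, these coefficients vanish for all $r\ge0$ exactly when $F_i$ divides $E_i$. So they generate $J$.
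\end{proof}

\section{Flat limits}\label{flat}

Let $O$ be a discrete valuation ring with fraction field $K$, valuation $\nu$, uniformizer $\pi$ and residue field $\Bbbk$. Fix $c\in(K^*)^{Q_0}$ with $\omega(d)=1$, and define the stability parameter
\[
\theta_i=\nu(c_i).
\]
Thus $\nu(\lambda^e)=\theta(e)$ and $\theta(d)=0$. The \emph{flat limit} of $\overline Z_c$ is the special fibre of its scheme-theoretic closure in $\overline\A_d$ over $O$.

Let $I\subset\cH_d\otimes O$ be the $O$-span of the $[f,g]$ for which $f,g$ have coefficients in $O$ and the dimension $e$ of $f$ satisfies $\theta(e)\ge0$. By \eqref{identities} and Proposition \ref{ideal}, $I\otimes K$ is the ideal of $Z_c$. We will show that
\begin{equation}\label{reduction}
\partial\colon\overline I=I/\pi I\longrightarrow\cH_d\otimes\Bbbk
\end{equation}
is injective. This says that $\pi r\in I$ implies $r\in I$, so that $I$ is the ideal of the closure of $Z_c$.

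Write $\{f,g\}$ for the class of $[f,g]$ in $\overline I$. It depends only on the reductions of $f$ and $g$ modulo $\pi$. Let $\overline I_+$ be the span of the $\{f,g\}$ with $\theta(e)>0$. For these we have $\partial\{f,g\}=f*g$.

\begin{lem}\label{positive}
The map $\partial$ takes $\overline I_+$ isomorphically onto the kernel of $\cH_d\otimes\Bbbk\to\cS_d$.
\end{lem}
\begin{proof}
Let $f,g,h$ have nonzero dimensions $e,e',e''$ with sum $d$. We claim that
\begin{equation}\label{slide}
\{f*g,h\}=\{f,g*h\}\qquad\text{if }\theta(e)>0\text{ and }\theta(e+e')>0 .
\end{equation}
By \eqref{identities} the difference of the two commutators is
\[
\lambda^e[g,h*f]=-\lambda^{e+e'}[h*f,g].
\]
If $\theta(e')\ge0$ the left side shows that this lies in $\pi I$. If $\theta(e')<0$ the right side does.

Expanding first $f$ and then the second entry in ordered monomials, we see from \eqref{slide} that $\overline I_+$ is spanned by classes $\{\phi,\phi'*h\}$. Here $\phi$ is a generator whose dimension $e$ has positive slope, and $\phi'*h$ is an ordered monomial with first factor $\phi'$, of dimension $e'$. Call such a class ordered if $\mu(e')<\mu(e)$.

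If it is not ordered then $\theta(e+e')>0$. So $h$ has nonzero dimension, and $\{\phi,\phi'*h\}=\{\phi*\phi',h\}$. Expand $\phi*\phi'$ in ordered monomials. In each of them the first factor either has dimension $e+e'$, or has slope larger than $\mu(e+e')$; and $\mu(e+e')\geq\mu(e)$. Using \eqref{slide} again, we obtain a combination of classes of the original form in which the pair $(\mu(e),|e|)$ has increased lexicographically. There are finitely many such pairs, so the ordered classes span $\overline I_+$.

The images of the ordered classes are the distinct ordered monomials with at least two factors. By Lemma \ref{pbw} these are a basis of the kernel.
\end{proof}

\begin{lem}\label{zero}
Assume the hypotheses of Theorem \ref{DM}, and that $\omega(e)\not\equiv1$ modulo $\pi$ for all $0<e<d$ with $\theta(e)=0$. Then $\partial$ induces an injection $L=\overline I/\overline I_+\to\cS_d$. Its image is homogeneous, and its cokernel has the Hilbert series of $V_d$.
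\end{lem}
\begin{proof}
The space $L$ is spanned by the $\{f,g\}$ with $\theta(e)=0$. We first check that this class depends only on the images of $f,g$ in $\cS$. By Lemma \ref{pbw} and the first identity in \eqref{identities}, it is enough to treat $f=f_1*f_2$ with $f_1$ of positive slope. Then
\[
[f_1*f_2,g]=[f_1,f_2*g]-\lambda^e[g*f_1,f_2],
\]
and both terms on the right reduce into $\overline I_+$. Moreover $\chi(e,d-e)=\chi(d-e,e)$, so the image of $L$ is homogeneous.

Filter $L$ by giving $\{f,g\}$ the sum of the levels of $f$ and $g$ in the filtration of Theorem \ref{DM}. Denote the associated graded spaces by $L'$ and $\cS'$. Then $L'$ is spanned by symbols $\{f,g\}$, bilinear in $f,g\in\cS'$ and satisfying \eqref{identities}. By \eqref{lambda} and the commutation rule, $\partial\{f,g\}=(1-\omega(e))\,f*g$ in $\cS'$. We therefore set
\[
B(f,g)=\frac{\{f,g\}}{1-\omega(e)},\qquad\text{so that}\quad\partial B(f,g)=f*g .
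\]
Notice that $\omega$ is multiplicative on $\ker\theta$, because $\chi$ is symmetric there. The first identity in \eqref{identities} now gives
\begin{equation}\label{Bsym}
B(g,f)=(-1)^{\chi(e,d-e)}B(f,g).
\end{equation}

Next let $f,g,h\in\cS'$ have nonzero dimensions $e,e',e''$ with sum $d$. Put
\[
w=\omega(e),\quad w'=\omega(e'),\quad X=\{f,g*h\},\quad Y=(-1)^{\chi(e,e')}\{g,f*h\}.
\]
The second identity in \eqref{identities} gives $\{f*g,h\}=X+wY$. Exchanging $f$ and $g$ gives $\{f*g,h\}=Y+w'X$. Hence $(1-w')X=(1-w)Y$, and $\{f*g,h\}=\frac{1-ww'}{1-w}X$. That is,
\begin{equation}\label{Bass}
B(f*g,h)=B(f,g*h).
\end{equation}

For $f_1,\dots,f_s\in V$ of total dimension $d$, with $s\ge2$, consider $B(f_1,f_2*\cdots*f_s)$. By \eqref{Bsym} and \eqref{Bass}, it changes under permutations by the same signs as $f_1*\cdots*f_s$. So it defines a linear map from the space of decomposable elements of $\cS'_d$ to $L'$. This map is onto by \eqref{Bass}, and $\partial$ is a left inverse of it.

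Thus $\partial$ identifies $L'$ with the decomposable elements, and its cokernel is $V_d$. The filtrations are exhaustive and bounded below, so the lemma follows.
\end{proof}

Recall that $d$ is \emph{$\theta$-coprime} if $\theta(e)\ne0$ for all $0<e<d$. In this case $d$ is indivisible, $\cM^\theta_d$ is smooth and projective, and $\mathfrak M_d\cong\cM_d^\theta\times B\C^*$. We normalize the universal bundles on $\cM_d^\theta$ so that $\bigotimes(\det\mathcal U_i)^{\rho_i}$ is trivial.

\begin{thm}\label{limit}
Let $Q$ be acyclic, let $\omega(d)=1$, and let $\theta=\nu(c)$.
\begin{enumerate}
\item[(i)] If $d$ is $\theta$-coprime, then the flat limit of $\overline Z_c$ is $\Spec H^*(\cM^\theta_d,\Bbbk)$. The coefficient of $z^{d_i-r}$ in $F_i$ specializes to $(-1)^rc_r(\mathcal U_i)$.
\item[(ii)] Suppose that $\operatorname{char}\Bbbk=0$, that $\bra-,-\ket$ vanishes on $\ker\theta$, and that $\omega(e)\not\equiv1$ modulo $\pi$ for all $0<e<d$ with $\theta(e)=0$. If there is a stable representation of dimension $d$, then the flat limit of $\overline Z_c$ is the spectrum of a graded algebra with Hilbert series $\sum_j\dim IH^{2j}(\cM^\theta_d)\,q^j$. Otherwise it is empty.
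\end{enumerate}
\end{thm}
\begin{proof}
In case (i) we have $\overline I=\overline I_+$. By Lemma \ref{positive}, the map \eqref{reduction} is injective with cokernel $\cS_d$. In case (ii), Lemmas \ref{positive} and \ref{zero} show that it is injective, with a graded cokernel having the Hilbert series of $V_d$. In both cases the cokernel is the ring of the flat limit of $Z_c$.

The splitting $\A_d\cong\mathbb G_a\times\overline\A_d$ is defined over $O$ and respects the grading. So this limit is the product of $\mathbb G_a$ with the flat limit of $\overline Z_c$. Passing to the latter means setting $\sum\rho_ic_1(\mathcal U_i)=0$, and it multiplies the Hilbert series by $1-q$.
\end{proof}

Every $\theta$ with $\theta(d)=0$ for which $d$ is coprime occurs in (i): take $c_i=\pm\pi^{\theta_i}$ with suitable signs.

Now let $c$ be defined over a field $\Bbbk$. Filter $\cO(\overline Z_c)$ by the images of the polynomials of degree at most $j$, and let $\gr\cO(\overline Z_c)$ be the associated graded ring.

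\begin{cor}\label{graded}
Let $Q$ be acyclic, let $c\in(\Bbbk^*)^{Q_0}$ be nonspecial, and let $\theta=\bra-,d\ket$.
\begin{enumerate}
\item[(i)] If $d$ is $\theta$-coprime, then $\gr\cO(\overline Z_c)\cong H^{2*}(\cM_d^\theta,\Bbbk)$ as graded rings.
\item[(ii)] Suppose that $\operatorname{char}\Bbbk=0$ and that $\bra-,-\ket$ vanishes on $\ker\theta$. Then $\dim\gr_j\cO(\overline Z_c)=\dim IH^{2j}(\cM^\theta_d)$ if there is a stable representation of dimension $d$, and $\overline Z_c$ is empty otherwise.
\end{enumerate}
In both cases $\overline Z_c$ is finite.
\end{cor}
\begin{proof}
Multiplying all roots by $t$ takes $\overline Z_c$ to $\overline Z_{c(t)}$, where $c_i(t)=t^{\theta_i}c_i$. The flat limit of this family at $t=0$ is cut out by the top degree forms of the ideal of $\overline Z_c$. So it is $\Spec\gr\cO(\overline Z_c)$. Now apply Theorem \ref{limit} with $O=\Bbbk[t]_{(t)}$.
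\end{proof}

\section{The $q$-deformed invariants as Hilbert functions}\label{hilbert}

We return to the quiver $\mathcal K$ and to $d=\PP$. The parameter $\theta=\bra-,d\ket$ gives its natural stability, so $\cM^\theta_d=\cM\PP$.

The invariant $\widehat N[d]$ is defined in \cite{FS} Definition 5.2 as a sum of Block--G\"ottsche counts, weighted by $q$-deformed ramification factors. We need only its relation to wall-crossing. Work in the completed algebra with $\hat e_e\hat e_{e'}=q^{\frac12\bra e,e'\ket}\hat e_{e+e'}$. Let ${\bf E}_1$, respectively ${\bf E}_2$, be the product of the $q$-dilogarithms $\prod_{r\ge0}(1+q^{r+\frac12}\hat e_i)^{-1}$ over the sources, respectively the sinks. By \cite{FS} equation (5.2), the commutator ${\bf E}_2^{-1}{\bf E}_1{\bf E}_2{\bf E}_1^{-1}$ is the clockwise product, over positive primitive directions $(a,b)$, of the elements
\begin{equation}\label{wall}
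\exp\Big(\sum_{e\text{ of direction }(a,b)}\frac{\widehat N[e]}{q^{\frac12}-q^{-\frac12}}\,\hat e_e\Big).
\end{equation}

\begin{defn}
For nonspecial $c$, the symmetrized Hilbert function of the scheme of curves \eqref{plane} is
\[
\widehat h[d](q)=q^{-\frac12(1-\chi(d,d))}\sum_j\dim\gr_j\cO(\overline Z_c)\,q^j .
\]
\end{defn}

As usual we write $[r]_q=(q^{\frac r2}-q^{-\frac r2})/(q^{\frac12}-q^{-\frac12})$.

\begin{thm}\label{comparison}
\begin{enumerate}
\item[(i)] Let $(|{\bf P}_1|,|{\bf P}_2|)$ be primitive. For every field $\Bbbk$ and all $u_i,v_j\in\Bbbk^*$ with $\omega(d)=1$, distinct or not, the scheme $\overline Z_c$ is finite, and
\[
\gr\cO(\overline Z_c)\cong H^*(\cM\PP,\Bbbk),\qquad\widehat h[\PP]=\widehat N[\PP].
\]
For distinct points over $\C$, the scheme $\overline Z_c$ is the moduli space $\mathcal C$ of stable maps.
\item[(ii)] Let $d=\PP$ be arbitrary, let $\Bbbk=\C$, and let $c$ be nonspecial. Then $\overline Z_c$ is finite and $\widehat h[d]$ is independent of $c$. It is the symmetrized intersection Poincar\'e polynomial of $\cM\PP$ if stable representations exist, and zero otherwise. Moreover
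\begin{equation}\label{multicover}
\widehat N[d]=\sum_{d=re}\frac{(-1)^{(r-1)\chi(e,e)}}{r[r]_q}\;\widehat h[e](q^r).
\end{equation}
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{maps} and Corollary \ref{graded}, only the comparison with $\widehat N$ remains. Given those results it is a consequence of \cite{FS} and \cite{Bo}; we include the short derivation in order to fix the signs.

For a family of graded spaces $W_e$, put
\[
\ch W=\sum_{e,j}\dim W_{e,j}\,q^{j+\frac12\chi(e,e)}\,\hat e_e .
\]
Euler's identity gives $\ch\cH={\bf E}_2^{-1}{\bf E}_1^{-1}$. By Lemma \ref{pbw} and the degree of \eqref{shuffle}, $\ch\cH$ is also the product, by decreasing slope, of the characters of the semistable parts. The first factor is ${\bf E}_1^{-1}$ and the last is ${\bf E}_2^{-1}$. Ordered factorizations are unique, so inverting and comparing with \eqref{wall} gives
\[
\log\ch\cS=\sum_{\theta(e)=0,\ e\neq0}\frac{\widehat N[e]}{q^{-\frac12}-q^{\frac12}}\,\hat e_e .
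\]

In the primitive case the coefficient of $\hat e_d$ on the left is that of $\ch\cS$ itself, namely $\widehat h[d]/(q^{-\frac12}-q^{\frac12})$. This proves (i).

In general we use Theorem \ref{DM}. A basis vector of $V_e$ with character $X$ contributes to $\ch\cS$ the factor $(1-X)^{-1}$ if $\chi(e,e)$ is even, and $1+X$ if it is odd. For fixed $e$ these characters add up to $\widehat h[e]\,\hat e_e/(q^{-\frac12}-q^{\frac12})$. Taking logarithms gives \eqref{multicover}.
\end{proof}

The condition $\omega(d)=1$ in (i) is only a normalization, achieved by rescaling $x$ and $y$. Since $\mathcal C$ has the expected dimension zero, its length is $N[\PP]$. So the ring isomorphism also proves $N[\PP]=\chi(\cM\PP)$ without any scattering diagram. For $k>1$ and distinct points, Proposition \ref{maps} shows that the BPS number $\widehat h[d](1)$ is $k$ times the length of $\mathcal C_1$, a finite scheme of birational maps.

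\begin{exa}
Let $\PP=(1+1,1+1+1)$, and let $t_{ij}$ be the root of $F_i$ minus the root of $G_j$. The six functions $t_{ij}$ span a space of dimension $4$, and \eqref{plane} reads
\[
t_{i1}t_{i2}t_{i3}=u_i,\qquad t_{1j}t_{2j}=v_j .
\]
Dividing, we find $t_{11}t_{12}=(u_1/v_3)\,t_{23}$ and five similar equations. The leading terms of the nine quadrics are $t_{1j}t_{2j}$ and $t_{ij}t_{ij'}$ with $j\ne j'$. These are the Stanley--Reisner relations of a hexagon. So $\gr\cO(\mathcal C)$ is the cohomology ring of the del Pezzo surface of degree $6$, and $\widehat h=q^{-1}+4+q$. This agrees with the tropical count in \cite{FS}.
\end{exa}

\begin{exa}
Let $\PP=(1+1,1+2)$, a case where the definition of $\widehat N$ involves cancellations. Translate so that $G_1=z$. Then $G_2=y-v_2$, and the root of $F_i$ must be $-u_i/v_2$. The remaining equation is $\omega(d)=1$. So $\mathcal C$ is a reduced point, and $\widehat N=1$.
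\end{exa}

\begin{exa}
To illustrate Corollary \ref{graded}(ii), take the quiver with three parallel arrows, $d=(2,2)$ and $c=(1,1)$. This is nonspecial, since $\omega(1,1)=-1$. Write $F_1=(z-h)^2-S$ and $F_2=z^2-S'$, and put $A=h^2+S-S'$, $A'=h^2+S'-S$. The congruence $F_2^3\equiv1$ modulo $F_1$ becomes
\[
A^3+12Ah^2S=1,\qquad h(3A^2+4h^2S)=0,
\]
and the other congruence gives the same equations for $A',S'$. They force $h$ to be a unit, and then $S=S'=-\frac34h^2$ and $h^6=-\frac18$. The Hilbert series is $1+q+\cdots+q^5$, and indeed the moduli space is $\mathbb P^5$.
\end{exa}

\begin{rmk}
In the primitive case, the symmetry of $\widehat N$ under $q\mapsto q^{-1}$ reflects a Cayley--Bacharach property of the curves. Let $n=\dim\cM\PP$, and let $\tau$ be a nonzero functional on $\cO(\mathcal C)$ which kills the polynomials of degree less than $n$. By Poincar\'e duality in $\gr\cO(\mathcal C)$, the form $\tau(fg)$ is nondegenerate. If $\mathcal C$ is reduced, $\tau$ is therefore a sum of evaluations with nonzero weights. So a polynomial of degree less than $n$ which vanishes at all the curves but one vanishes at the last one too.
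\end{rmk}

We finish with the tropical meaning of Theorem \ref{limit}, and with the limits of our results.

\subsection{Relation to tropical curves}
Let $K$ be complete, let $k=1$, and tropicalize by $(x,y)\mapsto(-\nu(y),-\nu(x))$. A point of $\overline Z_c$ over a finite extension of $K$ gives a rational tropical curve. Its incoming ends lie on the horizontal lines at heights $-\nu(u_i)$ and the vertical lines at $-\nu(v_j)$. Its outgoing edge is $\{r(a,b):r\ge r_0\}$, where $r_0=\max_{\alpha,\beta}(-\nu(\sigma_\alpha-\sigma_\beta))$.

The point contributes to the flat limit exactly when its roots are integral, that is when $r_0\le0$. So for $\theta$-coprime $d$, the curves whose outgoing edge contains the origin coalesce into $\Spec H^*(\cM_d^\theta,\Bbbk)$. Rescaling $z$ slides the origin along the outgoing line, and adds a multiple of $\bra-,d\ket$ to $\theta$. When a wall is crossed in this way, new curves enter the limit from infinity. If all parts equal $1$ and the lines are general, the flow tree formula \cite{AB} identifies the jump of the symmetrized Hilbert function with the sum of the Block--G\"ottsche multiplicities of the new tropical curves.

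\subsection{Special contact points}
Theorem \ref{comparison}(ii) fails for special $c$. Take $\PP=(1+1,1+1)$ and $u_1u_2=v_1v_2$. With $t_{ij}$ as above, the equations reduce to
\[
(1+u_2/v_1)\,t_{11}=(1+v_1/u_1)\,t_{12},\qquad t_{11}t_{12}=u_1 .
\]
The parameter $c$ is nonspecial exactly when both coefficients are nonzero. There are then two solutions, and $\widehat h=[2]_q$. If just one coefficient vanishes, $\overline Z_c$ is empty: the conic has broken into two lines through the contact point.

\subsection{General directions}
Let $m_i\in\Z^2$ be primitive vectors, and put $n_{ij}=\max(\det(m_i,m_j),0)$. For polynomials $F_i$ which are coprime at adjacent vertices, \eqref{eqs} says that the curve $z\mapsto\prod_jF_j(z)^{-m_j}$ in $\Z^2\otimes\C^*$ meets the toric boundary at prescribed points. If the $m_i$ lie in an open half plane then the quiver is acyclic, and Corollary \ref{graded} applies to these curves.

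One would like the Hilbert function to equal the Block--G\"ottsche count for arbitrary directions. This is false. Take
\[
m_1=(1,0),\quad m_2=(1,3),\quad m_3=(-3,-5),\qquad d=(1,1,1).
\]
Then $n_{12}=3$, $n_{23}=4$, $n_{31}=5$, and the tropical count is $[3]_q+[5]_q=[2]_q[4]_q$. Its coefficients are $1,2,2,2,1$.

Put $s_1=\sigma_2-\sigma_1$ and $s_2=\sigma_3-\sigma_2$. The curves are those for which $s_1^3$, $s_2^4$ and $(s_1+s_2)^5$ are nonzero and have prescribed ratios. So $s_1=\kappa s^4$ and $s_2=s^3$, where
\[
s^3(1+\kappa s)^5=\kappa'
\]
for nonzero constants $\kappa,\kappa'$. This scheme has the correct length $8$. However, the polynomials of degree at most $2$ in $s_1,s_2$ span $1,s^3,s^4,s^6,s^7,s^8$. These are independent on the scheme, because the equation has a nonzero term in $s^5$. The Hilbert function therefore begins $1,2,3$.

\subsection{Relation to quantum cohomology}
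Let $d$ be coprime for $\bra-,d\ket$ and have all entries equal to $1$. Then the relations of Lemma \ref{cuts} are Batyrev's relations \cite{Ba} for the toric variety $\cM^\theta_d$. This suggests that for all primitive classes $\cO(\mathcal C)$ is the small quantum cohomology ring of $\cM\PP$, with the positions of the points as quantum parameters. We have not proved this comparison with the Gromov--Witten product, and nothing above depends on it.

\begin{thebibliography}{FOOO}

\bibitem[AB1]{AB} H. Arg\"uz and P. Bousseau, \emph{The flow tree formula for Donaldson--Thomas invariants of quivers with potentials}, Compos. Math. 158 (2022).

\bibitem[AB2]{AB2} H. Arg\"uz and P. Bousseau, \emph{Quivers and curves in higher dimension}, Trans. Amer. Math. Soc. 378 (2025).

\bibitem[AtB]{AtB} M. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).

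\bibitem[Ba]{Ba} V. Batyrev, \emph{Quantum cohomology rings of toric manifolds}, Ast\'erisque 218 (1993).

\bibitem[BG]{BG} F. Block and L. G\"ottsche, \emph{Refined curve counting with tropical geometry}, Compos. Math. 152 (2016).

\bibitem[Bo]{Bo} P. Bousseau, \emph{The quantum tropical vertex}, Geom. Topol. 24 (2020).

\bibitem[CM]{CM} M.-W. Cheung and T. Mandel, \emph{Donaldson--Thomas invariants from tropical disks}, Selecta Math. 26 (2020).

\bibitem[DMa]{DMa} B. Davison and T. Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. 226 (2021).

\bibitem[DM]{DM} B. Davison and S. Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential, and quantum enveloping algebras}, Invent. Math. 221 (2020).

\bibitem[FGS]{FGS} B. Fantechi, L. G\"ottsche and D. van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. 8 (1999).

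\bibitem[FS]{FS} S. A. Filippini and J. Stoppa, \emph{Block--G\"ottsche invariants from wall-crossing}, Compos. Math. 151 (2015), arXiv:1212.4976.

\bibitem[FR]{FR} H. Franzen and M. Reineke, \emph{Semistable Chow--Hall algebras of quivers and quantized Donaldson--Thomas invariants}, Algebra Number Theory 12 (2018).

\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds I}, Duke Math. J. 151 (2010).

\bibitem[GW]{GW} E. Gonz\'alez and C. Woodward, \emph{Quantum cohomology and toric minimal model programs}, Adv. Math. 353 (2019).

\bibitem[GPS]{GPS} M. Gross, R. Pandharipande and B. Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).

\bibitem[KhS]{KhS} M. Khovanov and C. Sandvik, \emph{A categorification of cohomological Hall algebras}, arXiv:2612.33588.

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

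\bibitem[MR]{MR} S. Meinhardt and M. Reineke, \emph{Donaldson--Thomas invariants versus intersection cohomology of quiver moduli}, J. Reine Angew. Math. 754 (2019).

\bibitem[Mi]{Mi} G. Mikhalkin, \emph{Quantum indices and refined enumeration of real plane curves}, Acta Math. 219 (2017).

\bibitem[NS]{NS} N. Nekrasov and S. Shatashvili, \emph{Supersymmetric vacua and Bethe ansatz}, Nuclear Phys. B Proc. Suppl. 192--193 (2009).

\bibitem[OY]{OY} A. Oblomkov and Z. Yun, \emph{The cohomology ring of certain compactified Jacobians}, arXiv:1710.05391.

\bibitem[On]{On} R. Ontani, \emph{A Vafa--Intriligator formula for semi-positive quotients of linear spaces}, preprint (2025).

\bibitem[RW]{RW} M. Reineke and T. Weist, \emph{Refined GW/Kronecker correspondence}, Math. Ann. 355 (2013).

\end{thebibliography}

\end{document}
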